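\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\numberwithin{equation}{section}
\newcommand{\mr}{\mathbb R}
\newcommand{\mh}{\mathbb H}
\newcommand{\ms}{\mathbb S}
\newcommand{\eps}{\epsilon}
\newcommand{\p}{\partial}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\dv}{\operatorname{div}}

\title{Inverse Scattering on Almost Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A scattering kernel is attached to any complete manifold whose curvature is close to $-1$ near infinity, at a real energy below the continuous spectrum. The curvature need not converge, the potential need not decay, and the boundary at infinity carries no smooth structure. It is proved that, in dimension at least three, the kernel at a single energy determines the manifold, the metric and the potential up to the natural conformal gauge. For the Laplacian at a positive energy the manifold is determined up to isometry. The result is then applied to universal covers, where it gives an analogue of Mostow's theorem for Brownian motion: the harmonic measures of two closed, almost hyperbolic manifolds with the same fundamental group are mutually singular unless the manifolds are homothetic.
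\end{abstract}
\maketitle

\section{Introduction}

This paper concerns inverse scattering at a fixed energy on manifolds which resemble hyperbolic space near infinity. Joshi and S\'a Barreto \cite{JS} showed that, off a countable set of energies, one scattering matrix determines the Taylor series at infinity of an asymptotically hyperbolic metric. We show that one real energy determines the whole manifold, and that this has nothing to do with the existence of a Taylor series. It holds for perturbations of the hyperbolic metric which do not decay at all, and in particular for periodic ones.

All manifolds have dimension $n+1\geq3$. We fix a real number $\zeta>\frac n2$ and consider
$$P=\Delta_g+V+\zeta(\zeta-n),$$
where $\Delta_g\geq 0$ and $V$ is smooth and real. The pair $(g,V)$ is \emph{$\eps$-hyperbolic} if
$$|\nabla^k(\Rm-\Rm_{-1})|+|\nabla^kV|\leq\eps,\qquad 0\leq k\leq 1/\eps,$$
where $\Rm_{-1}$ is the tensor of constant curvature $-1$ built from $g$. An \emph{$\eps$-hyperbolic space} is a complete, simply connected manifold $X$ with such a pair, and $\overline X=X\cup\p X$ is its geodesic compactification. We say that $(M,g,V)$ has \emph{$\eps$-hyperbolic ends} if $M$ is the interior of a compact connected topological manifold $\overline M$ with nonempty boundary, and each point of $\p M$ has a neighbourhood which is identified with an open subset of some $\overline X$ by a homeomorphism preserving $g$ and $V$. Nothing is required of the compact part of $M$.

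Every asymptotically hyperbolic manifold with a short range potential is an example. So is every perturbation of one which is small near infinity, with finitely many covariant derivatives, whether or not it decays. To see this, interpolate with the hyperbolic metric outside a small coordinate half-ball. The universal cover of a closed $\eps$-hyperbolic manifold is an example of a different kind.

Suppose that $P$ is invertible on $L^2(M)$, with Green function $\cG$. Near a point of $\p M$ let $\varpi$ be the Green function of $X$ with a fixed pole. We shall see in section \ref{sec:green} that the \emph{scattering kernel}
\begin{equation}\label{theta}
\Theta(\xi,\eta)=\lim_{x\to\xi,\,y\to\eta}\frac{\cG(x,y)}{\varpi(x)\varpi(y)},\qquad \xi\neq\eta\in\p M,
\end{equation}
exists, and that the ratio of two choices of $\varpi$ is continuous and positive up to $\p M$. The weights can therefore be patched together. If $M$ is asymptotically hyperbolic then $\varpi$ may be replaced by the $\zeta$-th power of a boundary defining function, and $\Theta$ is a multiple of the Schwartz kernel of the scattering matrix $S(\zeta)$ off the diagonal \cite[Proposition 4.4]{JS}. If $M=X$ it is the Na\"\i m kernel of potential theory. A homeomorphism $f:\Gamma_1\to\Gamma_2$ between open sets $\Gamma_j\subset\p M_j$ \emph{preserves the scattering kernel} if, for some positive continuous function $a$,
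\begin{equation}\label{data}
\Theta_2(f\xi,f\eta)=a(\xi)a(\eta)\Theta_1(\xi,\eta),\qquad \xi\neq\eta\in\Gamma_1 .
\end{equation}

A \emph{conformal equivalence} is a diffeomorphism $F$ such that
\begin{equation}\label{gauge}
F^*g_2=u^{\frac4{n-1}}g_1,\qquad P_1(uF^*v)=u^{\frac{n+3}{n-1}}F^*P_2v\quad\text{for all }v,
\end{equation}
with $u$ smooth and $\log u$ bounded. If $F:M_1\to M_2$ is one, then $\cG_1(x,y)=u(x)u(y)\cG_2(Fx,Fy)$. Hence, if it extends to a homeomorphism of the compactifications, its boundary map satisfies \eqref{data}. In section \ref{sec:rec} we prove the converse.

\begin{thm}\label{main}
There is $\eps=\eps(n,\zeta)>0$ with the following property. Let $(M_j,g_j,V_j)$, $j=1,2$, have $\eps$-hyperbolic ends, let $P_j$ be invertible on $L^2(M_j)$, and let $f:\Gamma_1\to\Gamma_2$ preserve the scattering kernel.
\begin{enumerate}
\item Near each point of $\Gamma_1$, $f$ extends to a homeomorphism between open subsets of $\overline M_1$ and $\overline M_2$ which is a conformal equivalence in the interior.
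\item If $\Gamma_j=\p M_j$, then $f$ extends to a unique homeomorphism $\overline M_1\to\overline M_2$ which is a conformal equivalence in the interior.
\end{enumerate}
\end{thm}

The gauge disappears in the following two cases.

\begin{cor}\label{cor:iso}
If in part (2) we have $V_1=V_2=0$ and $\frac n2<\zeta<n$, then $f$ extends to an isometry.
\end{cor}

\begin{cor}\label{cor:pot}
If in part (2) we have $M_1=M_2=\mh^{n+1}$ with the hyperbolic metric and $f=\Id$, then $V_1=V_2$.
\end{cor}

In section \ref{sec:closed} we apply the theorem to closed manifolds. Brownian motion on the universal cover $X$ of a closed negatively curved manifold converges to a point of $\p X$. The law of this point is the harmonic measure, whose measure class does not depend on the starting point.

\begin{thm}\label{closed}
There is $\eps=\eps(n)>0$ with the following property. Let $Z_1,Z_2$ be closed connected manifolds of dimension $n+1\geq3$ with $\eps$-hyperbolic metrics and universal covers $X_1,X_2$. Let $f:\p X_1\to\p X_2$ be the boundary map of an isomorphism $\pi_1(Z_1)\to\pi_1(Z_2)$, and let $\nu_j$ be the harmonic measures. Then either $f_*\nu_1$ and $\nu_2$ are mutually singular, or the isomorphism is induced by a homothety $Z_1\to Z_2$.
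\end{thm}

The two manifolds are not assumed to be diffeomorphic, and they need not carry hyperbolic metrics, see \cite{GT}. The theorem is false for surfaces, where harmonic measure depends only on the conformal class, a fact exploited by Katok \cite{Ka}. Our $\eps$ comes from compactness arguments and is not explicit, and we do not treat non-real $\zeta$.

Our approach owes much to the recent solution of the smooth anisotropic Calder\'on problem by OpenAI \cite{O1,O2}, and to its extension and simplification by C\^arstea, Feizmohammadi, Krupchyk and Uhlmann \cite{CFKU}. From \cite{O1} we take the idea of a mixed Green kernel, which solves one equation in each variable, transfers solutions from one manifold to the other, and is continued through shrinking tubes about the diagonal. The integration by parts which controls it in Lemma \ref{step} is the one introduced in \cite{CFKU}. We also quote the main theorem of \cite{CFKU} to treat the compact part of $M$.

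Those arguments start from an open set where the two operators agree, which is supplied by boundary determination. Here there is no boundary determination. The operators are not known to agree anywhere, even asymptotically, and initially there is no map with which to compare them. Two ingredients take the place of the known region. The first is a H\"older estimate for unique continuation from the ideal boundary, with exponent close to one (section \ref{sec:ucp}). It lets us build the mixed kernel, and then the map $F$, from $\Theta$ alone (section \ref{sec:mixed}). The second is the absence of bounded conformal Killing tensors on hyperbolic cones, which forces the higher moments of the kernel to vanish (section \ref{sec:diag}).

For asymptotically hyperbolic manifolds, S\'a Barreto \cite{SB} proved that the scattering matrices at all energies determine the metric, and Hora and S\'a Barreto \cite{HS} did so with partial data. At one energy, global results were obtained for compactly supported potentials by Isozaki \cite{I}, for Einstein metrics by Guillarmou and S\'a Barreto \cite{GS}, and for metrics admitting separation of variables in \cite{DKN,Go}. Unique continuation from a smooth conformal boundary is due to Mazzeo \cite{M}. All of these works use an expansion at infinity. The Euclidean situation is very different, since even Schwartz potentials in the plane can be transparent at one energy \cite{GN}. Theorem \ref{closed} may be compared with the local rigidity of the marked length spectrum, proved by Guillarmou and Lefeuvre \cite{GL}, with Brownian paths in place of geodesics.

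\section{The Green Function and The Scattering Kernel}\label{sec:green}

In this section we collect what we need about an $\eps$-hyperbolic space $X$, and justify \eqref{theta}. Constants are independent of $X$, of base points and of small $\eps$, unless we say otherwise, and $o(1)$ denotes a quantity tending to zero with $\eps$ with the same uniformity. A bound ``with derivatives'' holds to any given order once $\eps$ is small; only finitely many orders will be used. Interior elliptic estimates, interior unique continuation and the three-ball inequality are used freely.

A point $o\in X$ and a frame there identify $\overline X$ with the closed ball $\overline\mh=\mh^{n+1}\cup\ms^n$, through the exponential maps. We call this a \emph{chart centred at $o$}. In a chart, $g$ converges to the hyperbolic metric on compact sets as $\eps\to0$, with derivatives. If two centres are a bounded distance apart, the transition map is within $o(1)$ of an isometry, uniformly on $\overline\mh$. This follows from the local convergence and the exponential convergence of asymptotic geodesics.

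Let $t=d(o,\cdot)$ and $U=\nabla^2t-g+dt^2$. The Riccati equation reads $\nabla_{\p_t}U+2U+U^2=O(\eps)$. Its derivatives are damped linear equations for the $\nabla^kU$, and so
\begin{equation}\label{ricc}
|\nabla^kU|\leq C_k(\eps+e^{-t}),\qquad t\geq1 .
\end{equation}
The radial extension of a smooth function on $\ms^n$ has gradient $O(e^{-t/2})$. After averaging over unit balls, as in \cite{AS}, the same holds for its higher derivatives. So for any cone with vertex $o$ and axis ending at $\xi\in\p X$, there is $0\leq\chi\leq1$, with $\nabla^k\chi=O(e^{-t/2})$ for $k\geq1$, which for large $t$ equals $1$ outside the cone and $0$ on the cone of half the aperture. For small $\beta>0$ put
\begin{equation}\label{psi}
\psi=1-e^{-\beta(t-L)}-\chi,\qquad m_0=\beta e^{-\beta(t-L)} .
\end{equation}
Then $\{\psi>0\}$ lies in the part $t>L$ of the cone, and each $\{\psi>s\}$, $s<1$, contains all points of $X$ near $\xi$. If $L$ is large in terms of $\beta$ and the aperture, and $\eps$ is small in terms of $\beta$ alone, then on $t>L$
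\begin{equation}\label{psi2}
d\psi=m_0(dt+O(\beta)),\quad \nabla^2\psi=m_0(g-dt^2+O(\beta)),\quad \Delta^2\psi=O(\beta m_0),
\end{equation}
with implied constants depending only on $n$.

On $X$ we have $P\geq(\zeta-\frac n2)^2-o(1)$. Let $G>0$ be its Green function, and normalize the weight by $\varpi=\min(1,G(o,\cdot))$. The function $e^{-st}$ is a supersolution for any fixed $s\in(\frac n2,\zeta)$ and small $\eps$. Hence
\begin{equation}\label{decay}
\varpi\leq Ce^{-(\zeta-o(1))t},
\end{equation}
whereas the volume density in polar coordinates is $O(e^{(n+o(1))t})$. In particular $\|\varpi\|_{L^2}\leq C$. We use two results of Ancona \cite{A}; see also \cite{AS}, and \cite{KL} for the uniformity of the constants.

\begin{enumerate}
\item[(A1)] If $z$ lies on the geodesic from $x$ to $y$, at distance at least $1$ from both, then $C^{-1}G(x,y)\leq G(x,z)G(z,y)\leq CG(x,y)$.
\item[(A2)] There is $\alpha>0$ such that the following holds for all open sets $\cN'\Subset\cN\subset\overline\mh$. If $Pv=0$ and $|v|\leq\varpi$ in $\cN$, then $v/\varpi$ is continuous up to the boundary, and
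$$\Big|\frac v\varpi(x)-\frac v\varpi(x')\Big|\leq C_{\cN,\cN'}\,e^{-\alpha d(o,[x,x'])},\qquad x,x'\in\cN'.$$
\end{enumerate}
The second is the H\"older form of the boundary Harnack inequality, applied to the positive solutions $v+2G(o,\cdot)$ and $G(o,\cdot)$. By (A1) and Harnack's inequality, $G(x,y)\leq C\varpi(x)\varpi(y)$ when $x,y$ are a fixed distance apart in the closed ball.

\begin{lemma}\label{L2}
If $\cN'\Subset\cN$ and $Pv=0$ in $\cN$, then $|v|\leq C\|v\|_{L^2(\cN)}\varpi$ on $\cN'$.
\end{lemma}
\begin{proof}
Take a cutoff $\chi$ with bounded derivatives, supported in $\cN$ and equal to $1$ near $\overline{\cN'}$. Then $\chi v=G[P,\chi]v$ and $\|[P,\chi]v\|_{L^2}\leq C\|v\|_{L^2(\cN)}$. Apply the last bound on $G$ and the Cauchy--Schwarz inequality.
\end{proof}

We call a solution \emph{decaying} near a boundary point if it is square integrable there, or equivalently $O(\varpi)$. Its \emph{trace} $\tr v$ is the boundary value of $v/\varpi$.

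In a chart, any limit of the Green functions as $\eps\to0$ is a fundamental solution on $\mh^{n+1}$ which is square integrable at infinity, so it is the hyperbolic Green function $G_\mh$. By (A2), $G/(\varpi\otimes\varpi)$ converges uniformly on compact subsets of $\overline\mh\times\overline\mh$ off the diagonal. By (A1) its boundary value $\Theta^X$ is at least $c\,\varpi(z)^{-2}$, where $z$ is the point of the geodesic $(\xi,\eta)$ nearest to $o$. So $\Theta^X$ tends to infinity uniformly at the diagonal, and
\begin{equation}\label{chord}
\Theta^X(\xi,\eta)^{-1/2\zeta}=c_{n,\zeta}|\xi-\eta|+o(1)\qquad\text{uniformly on }\ms^n\times\ms^n .
\end{equation}

Now let $M$ have $\eps$-hyperbolic ends and agree with $X$ on $\cN$. Then $H=\cG-G$ solves the equation in each variable and is the kernel of a bounded operator on $L^2(\cN)$. Lemma \ref{L2} and duality give $\|H(x,\cdot)\|_{L^2}\leq C_M\varpi(x)$, and a second application gives
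\begin{equation}\label{H}
|H(x,y)|\leq C_M\varpi(x)\varpi(y),\qquad x,y\in\cN' .
\end{equation}
The same argument applies to $\cG$ on disjoint neighbourhoods. By (A2) the limit \eqref{theta} exists and is continuous, and $\Theta=\Theta^X+O(1)$ near the diagonal. Finally, any two weights $\varpi$ are both decaying solutions near the boundary, so their ratio is continuous and positive.

\section{Unique Continuation From Infinity}\label{sec:ucp}

In this section we show that a decaying solution is controlled by its trace. All that (A2) says about a solution with zero trace is that it is $O(e^{-\alpha t}\varpi)$, and there is no expansion with which to improve this. We therefore need a Carleman estimate which holds down to the decay rate of the Green function.

\begin{lemma}\label{carl}
Let $\kappa>0$ and $\sigma=\zeta-\frac n2+\kappa$. If $\beta$ and $\eps$ are small in terms of $\kappa$, then for all $\tau\geq0$ and $\phi=\sigma t+\tau\psi$,
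$$\|e^\phi v\|_{L^2}\leq C\|e^\phi Pv\|_{L^2},\qquad v\in C_c^\infty(\{\psi>0\}).$$
\end{lemma}
\begin{proof}
Put $m=\sigma+\tau m_0$. Then $|\nabla m|\leq\beta m$, and \eqref{psi2} holds with $\phi,m$ in place of $\psi,m_0$. Let $w=e^\phi v$ and $J=\int m|\nabla w|^2+m^3w^2$. We have $e^\phi Pv=P_+w+P_-w$, where
$$P_+=P-|\nabla\phi|^2,\qquad P_-=2\nabla\phi\cdot\nabla-\Delta\phi,$$
and
$$2\langle P_+w,P_-w\rangle=\int4\nabla^2\phi(\nabla w,\nabla w)+\big(4\nabla^2\phi(\nabla\phi,\nabla\phi)-\Delta^2\phi-2\nabla\phi\cdot\nabla V\big)w^2 .$$
Writing $\nabla^\perp$ for the gradient along the spheres, we obtain
\begin{equation}\label{c1}
\|P_+w\|^2+\|P_-w\|^2+4\int m|\nabla^\perp w|^2\leq\|e^\phi Pv\|^2+C\beta J .
\end{equation}
Let $Yw=\p_tw+\frac n2w$. Then $P_-w=2mYw+O(\beta m)(|\nabla w|+|w|)$, so
\begin{equation}\label{c2}
\int m(Yw)^2\leq C\|P_-w\|^2+C\beta J .
\end{equation}
Since $\dv\p_t=n+O(\beta)$, we have $\int m(Yw)^2=\int m((\p_tw)^2-\frac{n^2}4w^2)+O(\beta)J$. Therefore
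$$\langle P_+w,mw\rangle=\int m\big(|\nabla^\perp w|^2+(Yw)^2\big)-\int m\big(m^2-(\zeta-\tfrac n2)^2\big)w^2+O(\beta)J .$$
Here $m^2-(\zeta-\frac n2)^2\geq c_\kappa m^2$, and the left side is $O(\|P_+w\|J^{1/2})$. With \eqref{c1} and \eqref{c2} this gives $J\leq C_\kappa(\|e^\phi Pv\|^2+\beta J)$, and the last term is absorbed.
\end{proof}

\begin{prop}\label{holder}
Let $\theta<1$ and let $\eps$ be small in terms of $\theta$. For each $\xi\in\ms^n$ and each neighbourhood $\cN$ of $\xi$ in $\overline\mh$, there are a neighbourhood $W$ of $\xi$ and a constant $C$ such that, in any chart, solutions in $\cN$ with $v/\varpi$ bounded satisfy
$$\sup_W|v/\varpi|\leq C\Big(\sup_{\cN\cap\ms^n}|\tr v|\Big)^\theta\Big(\sup_\cN|v/\varpi|\Big)^{1-\theta}.$$
\end{prop}
\begin{proof}
Choose $\kappa$ with $1-2\kappa-2\kappa/\alpha\geq\theta$, then $\beta$ as in Lemma \ref{carl}, and then the cone and $L$ so that $\{\psi>0\}$ lies well inside $\cN$. Suppose $|v|\leq\varpi$ and $|\tr v|\leq\delta$, where $0<\delta\leq1$. Put $\tau=\log(1/\delta)$ and $t_0=\tau/\alpha$. On $\{\psi>0\}$ we have $|v|+|\nabla v|\leq C\varpi$, and by (A2) this improves to $C\delta\varpi$ where $t\geq t_0$.

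Multiply $v$ by a cutoff which equals $1$ on $\{\psi\geq\kappa,\ t\leq t_0\}$ and is supported in $\{\psi>0,\ t<t_0+1\}$. By \eqref{decay}, $\|e^{\sigma t}\varpi\|_{L^2(t<t_0+1)}\leq Ce^{2\kappa t_0}$. Since $\psi\leq1$, Lemma \ref{carl} gives
$$e^{(1-\kappa)\tau}\|v\|_{L^2(\psi>1-\kappa,\ t<t_0)}\leq Ce^{2\kappa t_0}(e^{\kappa\tau}+e^\tau\delta).$$
Adding the region $t\geq t_0$, we find $\|v\|_{L^2(\psi>1-\kappa)}\leq C\delta^\theta$. Now apply Lemma \ref{L2}.
\end{proof}

\begin{cor}\label{ucp}
A solution on a connected open set which is decaying with zero trace near one boundary point vanishes. In particular, if $\cG(y,\cdot)$ and $c\,\cG(y',\cdot)$ have the same trace on a nonempty open set, then $y=y'$ and $c=1$.
\end{cor}

\section{Constructing the Mixed Kernel}\label{sec:mixed}

In this section we assume the hypotheses of Theorem \ref{main}, and construct a map $T$ which takes solutions of $P_2$ to solutions of $P_1$. We fix $\xi_0\in\Gamma_1$, and let $X_1,X_2$ be the model spaces at $\xi_0$ and $f\xi_0$. Decaying solutions $v_1,v_2$ of $P_1,P_2$ are said to \emph{match} where
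\begin{equation}\label{match}
(\tr v_2)\circ f=a\tr v_1 .
\end{equation}
When the weights $\varpi_j$ are changed, $a$ changes so as to preserve \eqref{data}, and \eqref{match} is unaffected.

We begin with a version of the cross theorem for separately harmonic functions; compare \cite[Section 3]{O1} and \cite[Appendix A]{CFKU}. The norms are supremum norms.

\begin{lemma}\label{cross}
For $i=1,2$ let $E_i\subset\Omega_i$ be compact metric spaces, $W_i\subset\Omega_i$, and $\mathcal H_i\subset C(\Omega_i)$ a closed subspace on which
\begin{equation}\label{three}
\|v\|_{W_i}\leq C\|v\|_{E_i}^{\theta_i}\|v\|_{\Omega_i}^{1-\theta_i},\qquad 0<\theta_i<1,\quad\theta_1+\theta_2>1 .
\end{equation}
Let $k$ be continuous on $(E_1\times\Omega_2)\cup(\Omega_1\times E_2)$, with $|k|\leq1$, $k(x,\cdot)\in\mathcal H_2$ for $x\in E_1$, and $k(\cdot,y)\in\mathcal H_1$ for $y\in E_2$. Then $k$ extends to $W_1\times W_2$, with a bound depending only on $C$ and the $\theta_i$, so that in each variable it is a uniform limit of elements of $\mathcal H_i$.
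\end{lemma}
\begin{proof}
Let $x\in W_1$. By \eqref{three}, $|v(x)|\leq C(2^{l(1-\theta_1)}\|v\|_{E_1}+2^{-l\theta_1}\|v\|_{\Omega_1})$ for $l\geq0$. The Hahn--Banach theorem gives measures $\mu_l$ on $E_1$, of mass at most $C2^{l(1-\theta_1)}$, with $|v(x)-\mu_l(v)|\leq C2^{-l\theta_1}\|v\|_{\Omega_1}$ on $\mathcal H_1$. Put $k_l=\int k(x',\cdot)\,d\mu_l(x')\in\mathcal H_2$. Then $k_{l+1}-k_l$ is $O(2^{-l\theta_1})$ on $E_2$ and $O(2^{l(1-\theta_1)})$ on $\Omega_2$, hence $O(2^{l(1-\theta_1-\theta_2)})$ on $W_2$. So $k_l$ converges uniformly on $W_2$, and to $k(x,\cdot)$ on $E_2$. If $\mu'_l$ are the corresponding measures for $y\in W_2$, then $k_l(y)-\mu_l'(k_l)=O(2^{l(1-\theta_1-\theta_2)})$. The limit is therefore $\lim(\mu_l\otimes\mu_l')(k)$, and is unchanged if the roles of the variables are exchanged.
\end{proof}

A bounded function which solves an elliptic equation in each variable is jointly continuous and solves the sum of the equations, so it is smooth. We call such functions \emph{joint solutions}.

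Next we compare the two boundaries. We now regard $\mh^{n+1}$ as the upper half-space. Fix $p\in\p X_1\setminus\{\xi_0\}$, and use only charts of $X_1$ in which $p=\infty$. In a chart the weight $\varpi$ always has its pole at the centre.

\begin{lemma}\label{mob}
There is a neighbourhood $\cD_1$ of $\xi_0$ such that for each $x\in\cD_1\cap X_1$ there are $x^*\in X_2$, and charts centred at $x$ and $x^*$, in which
$$f=\Id+o(1),\qquad a=1+o(1),\qquad \cG_j-G_j=o(1)\,\varpi_j\otimes\varpi_j$$
on each fixed compact subset of $\mr^n$, or of the closed half-space. For small $\eps$ these compact sets lie in the regions where $f$, $f^{-1}$ and $\cG_j$ are defined.
\end{lemma}
\begin{proof}
Shrink $\Gamma_j$ so that $\Theta_j/\Theta^{X_j}$ is within $\eps$ of $1$ there. As $x\to\xi_0$, the complement of any neighbourhood of $\xi_0$ shrinks to $\infty$ in the charts centred at $x$. Take three fixed points $\xi_1,\xi_2,\xi_3\in\mr^n$ in such a chart, and centre the chart of $X_2$ at a point from which the $f\xi_i$ are uniformly separated. By \eqref{data} and \eqref{chord}, with chordal distances and $b=a^{-1/2\zeta}$,
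$$|f\xi-f\eta|+o(1)=b(\xi)b(\eta)\big(|\xi-\eta|+o(1)\big).$$
So the $b(\xi_i)$ are bounded above and below. For any $\xi$ there is an $i$ such that $\xi$ is far from $\xi_i$ and $f\xi$ is far from $f\xi_i$, so the same is true of $b(\xi)$. Along any sequence with $\eps\to0$, the Arzel\`a--Ascoli argument now gives a subsequence on which $f$ and $b$ converge locally uniformly. The limit of $f$ preserves cross-ratios and is therefore a M\"obius map. Moving the centre in $X_2$ a bounded distance and changing the frame, we make it the identity, and then $b\to1$. This proves the first two claims.

By degree theory $f(\Gamma_1)$ contains any given compact subset of $\mr^n$ for small $\eps$. Also $x^*\to f\xi_0$ as $x\to\xi_0$. So the complement of a fixed neighbourhood of $\overline{\Gamma}_2$ has small diameter in the second chart, and it must lie near $\infty$. If $\varpi^0_j$ is the weight for which \eqref{H} was obtained, (A1) now gives $\varpi_1^0\leq C\varpi_1^0(x)\varpi_1$ and $\varpi_2^0\leq C\varpi_2^0(x^*)\varpi_2$ on compact subsets of the closed half-space. The third claim follows on shrinking $\cD_1$.
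\end{proof}

\begin{prop}\label{transfer}
There is a constant $R$ such that for each $x_0\in\cD_1\cap X_1$ there is a linear map $T$ from solutions of $P_2$ on $B(x_0^*,R)$ to solutions of $P_1$ on $B(x_0,2)$. In the charts of Lemma \ref{mob}, $Tv=v+o(1)\sup|v|$ with derivatives. If $v$ is a solution on $B(x^*,R+3)$, then $Tv(x)$ does not depend on the choice of $x_0\in B(x,2)$.
\end{prop}
\begin{proof}
For $\eta\in\mr^n$ and $s>0$ consider the subsets of the closed half-space
\begin{gather*}
\Omega=\{2s\leq|z-\eta|\leq8s\},\qquad W=\{3s<|z-\eta|<7s\},\\
\Omega'=\{|z-\eta|\leq s\},\qquad W'=\{|z-\eta|<cs\},
\end{gather*}
and let $E,E'$ be the parts of $\Omega,\Omega'$ in $\mr^n$. On each of $\Omega,\Omega'$ we take the space of continuous functions $v/\varpi$ with $v$ a solution. Proposition \ref{holder} with $\theta=\frac12$, followed by a chain of three-ball inequalities, gives \eqref{three} for $E,W,\Omega$ with some $\theta_1>0$. Proposition \ref{holder} with an exponent $\theta_2>1-\theta_1$ gives it for $E',W',\Omega'$ with some $c\in(0,1)$. We choose $\theta_1,\theta_2,c$ for $(\eta,s)=(0,1)$, leaving some room in the sets. By recentring the charts, they serve for any given $(\eta,s)$ once $\eps$ is small.

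Write $\widehat\cG_j=\cG_j/(\varpi_j\otimes\varpi_j)$. Place $\Omega$ in $\overline X_1$ and $\Omega'$ in $\overline X_2$, or the reverse, and define on the cross
$$k(x,f\xi')=a(\xi')\widehat\cG_1(x,\xi'),\qquad k(\xi,y)=a(\xi)^{-1}\widehat\cG_2(f\xi,y).$$
The two definitions agree on their overlap precisely because of \eqref{data}, and $k$ is uniformly bounded. Lemma \ref{cross} gives a joint solution $K_0=(\varpi_1\otimes\varpi_2)k$ of $P_1,P_2$ on $W\times W'$, or on $W'\times W$, such that
\begin{equation}\label{char}
\cG_1(x,\cdot)\text{ matches }K_0(x,\cdot),\qquad K_0(\cdot,y)\text{ matches }\cG_2(\cdot,y).
\end{equation}
By (A2), any limit of $K_0(x,\cdot)$ as $\eps\to0$ has the same trace as $G_\mh(x,\cdot)$. Corollary \ref{ucp} then shows that $K_0=G_\mh+o(1)$ locally in the interior.

If two of these products meet, then in one of the variables their intersection is the intersection of at most three hyperbolic half-spaces. In the Klein model this set is given by at most $3\leq n+1$ strict affine inequalities. It is therefore convex and contains, with each of its points, a ray to the boundary. By \eqref{char} and Corollary \ref{ucp} the two kernels agree. The products cover all pairs $(x,y)$ in which one point has height less than $\frac c6|x-y|$: take for $\eta$ the foot of that point, and for $5s$ the Euclidean distance from $\eta$ to the other. Thus they cover all pairs whose hyperbolic distance is at least some $R_0$.

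Let $R=R_0+15$. Finitely many products cover $\overline{B(x_0,3)}\times\{|d(x_0^*,y)-R|\leq10\}$, so $K_0$ is defined there for small $\eps$. Put
\begin{equation}\label{flux}
Tv(x)=\int K_0(x,y)P_2(\chi v)(y)\,dy,
\end{equation}
where $\chi\in C_c^\infty(B(x_0^*,R))$ equals $1$ on $B(x_0^*,R-1)$. By Green's formula the integral is unchanged if the transition region of $\chi$ is moved within the annulus. With $G_2$ in place of $K_0$ it equals $v(x)$, so $Tv=v+o(1)\sup|v|$.

For two centres $x_0$ at distance at most $4$, the transition maps in $X_1$ and $X_2$ are within $o(1)$ of the same isometry, since $f$ is almost the identity in both pairs of charts. On compact sets the rays used above persist under this small change. As \eqref{char} does not depend on the charts, the two kernels $K_0$ agree, and so do the values \eqref{flux}.
\end{proof}

We now use $T$ to choose the map $F$. Let $N$ be a large integer, which will be fixed in section \ref{sec:diag} in terms of $n$. For a solution $v$ of $P_2$ let $v_k$ be the trace-free symmetric part of $\nabla^kv$. The equation expresses the $k$-jet of $v$ linearly in terms of $v_0,\dots,v_k$. Conversely, for trace-free symmetric tensors $b=(b_0,\dots,b_{N+2})$ at $y$ there is a solution $v^{y,b}$ on $B(y,R+10)$ with $v^{y,b}_k(y)=b_k$, which is linear in $b$, smooth in $y$, and bounded with derivatives. Indeed, in hyperbolic space separation of variables gives finitely many solutions realizing all $b$ near a given point. Perturb them by solving a Dirichlet problem on a large ball, take linear combinations, and use a partition of unity in $y$.

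Define $F(x)$ to be the point $y$ near $x^*$ at which
$$Tv^{y,b}(x)=0\quad\text{for all }b=(0,b_1,0,\dots,0),$$
and put $u(x)=Tv^{F(x),(1,0,\dots,0)}(x)$. In the charts the left side above is $b_1\cdot(x-y)+O(|x-y|^2)+o(1)$. By the implicit function theorem $F$ is well defined and smooth, and $F=\Id+o(1)$, $u=1+o(1)$ with derivatives.

Hence $F$ takes geodesics to curves of speed $1+o(1)$ and geodesic curvature $o(1)$. Along such a curve in $X_2$ the distance from the initial point grows at rate at least $\frac12$. So, after shrinking $\cD_1$, $F$ is a bi-Lipschitz embedding and extends continuously and injectively to the boundary. The image of the geodesic from $p$ to $\xi$ points, up to $o(1)$, towards $f\xi$, so the extension is $f$. By invariance of domain $\cD=F(\cD_1)$ is a neighbourhood of $f\xi_0$.

Until the end of section \ref{sec:diag} we identify $\cD_1$ with $\cD$ by means of $F$, write $X,g,P,G$ for $X_2,g_2,P_2,G_2$, and replace $T$ by $u^{-1}T$. Then $T$ takes solutions of $P$ to solutions of
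\begin{equation}\label{Q}
P'=\varphi u^{-1}P_1u=P+Q,
\end{equation}
where the function $\varphi=1+o(1)$ is chosen to make the principal symbol of $Q$ trace-free. Define trace-free symmetric tensors $T_k$ by $Tv^{x,b}(x)=\sum T_k(x)\cdot b_k$. By construction
\begin{equation}\label{norm}
T_0=1,\qquad T_1=0,\qquad T_k=o(1)\ \ (k\geq2),\qquad Q=o(1),
\end{equation}
with derivatives. Finally we define the \emph{mixed kernel}
\begin{equation}\label{K}
K(x,y)=T[G(\cdot,y)](x),\qquad x\in\cD,\quad d(x,y)>R+4 .
\end{equation}
It is a joint solution of $P',P$, and $K=G+o(1)$. Since $K(x,\cdot)$ is the potential of the compactly supported distribution which represents $v\mapsto Tv(x)$, formula \eqref{flux} holds with $K$ in place of $K_0$ and a larger cutoff. If $K(x,\cdot)$ extends as a solution to the exterior of a smaller ball, then \eqref{flux} defines $Tv(x)$ for any solution $v$ near that ball. Formula \eqref{K} then persists outside the ball, by unique continuation in $y$.

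\section{Continuation to the Diagonal}\label{sec:diag}

In this section we prove that $Q$ vanishes near infinity. Fix $\beta$ small, an aperture and $L$, and let $\psi$ be a function \eqref{psi} on $X$, with any vertex and axis. By \eqref{psi2}, on $\{\psi>0\}$ the Hessian of $\psi$ has positive trace on every two-plane. Moreover, as $t$ is convex, each set $\{\psi>s\}$, $s\geq0$, contains with any point $x$ the whole geodesic cone with vertex $x$, axis $\nabla t$ and aperture $\pi/3$.

\begin{prop}\label{vanish}
There is a constant $L_0$ such that, if $\eps$ is small and $\cD$ contains the $L_0$-neighbourhood of $\{\psi>0\}$, then $Q=0$ on $\{\psi>\frac12\}$.
\end{prop}

The proof is an induction on the radius of the tube outside which $K$ is defined. We need two preliminary lemmas. The first is a form of the continuation criterion of \cite[Proposition 3.3]{O1}, and we include its proof to exhibit the uniformity.

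\begin{lemma}\label{hartogs}
Let $L_1,L_2$ be smooth real second order operators near $0\in\mr^{n+1}$, with the principal parts of the Laplacians of metrics $g^1,g^2$. Let $\rho$ be smooth and vanish at $(0,0)$, with partial gradients $e_1,e_2\neq0$ there. Suppose that its Hessian at $(0,0)$ for the product metric satisfies
$$\nabla^2\rho(z,z)\geq b\sum_{i=1,2}\big(|z_i^\perp|^2-\tfrac14|z_i|^2\big),\qquad b>0,$$
where $z_i^\perp$ is the part of $z_i$ orthogonal to $e_i$. Then any joint solution on $\{\rho>0\}$ extends to a neighbourhood of $(0,0)$, where it is bounded by $C$ times its former supremum. The neighbourhood and $C$ are uniform when the coefficients and $\rho$ are bounded with derivatives, and $b$, $|e_i|$ and the ellipticity are bounded below.
\end{lemma}
\begin{proof}
In normal coordinates put $\ell_i(x)=e_i\cdot x+\frac b2(|x^\perp|^2-\frac13|x|^2)$ and $\ell_i'=\ell_i+\frac b{30}|x|^2$. On a product of small closed balls $B_i$ we have $\rho(x,y)\geq\ell_1'(x)+\ell_2'(y)$. The Hessian of $\ell_i$ has positive trace on every two-plane containing $\nabla\ell_i$. So the Carleman estimate $\|e^{\tau\ell_i}w\|_{L^2}\leq C\|e^{\tau\ell_i}L_iw\|_{L^2}$ holds for $w$ supported in $B_i$ and large $\tau$ \cite[Theorem 8.3.1]{H}. For small $s$ consider the subsets of $B_i$
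$$\Omega_i=\{\ell_i\geq-s\},\qquad E_i=\Omega_i\cap\{\ell_i'\geq s+s^3\},\qquad W_i=\{\ell_i>-s^3/2\}.$$
The cross $(E_1\times\Omega_2)\cup(\Omega_1\times E_2)$ lies in $\{\rho\geq s^3\}$.

Multiply a solution $v$ on $\Omega_i$ by a cutoff which equals $1$ on $\{\ell_i\geq-s+2s^3,\ \ell'_i\leq s+2s^3\}$ and is supported in $\{\ell_i>-s+s^3,\ \ell_i'<s+3s^3\}\Subset B_i$. Where the cutoff is not locally constant, either $\ell_i\leq-s+2s^3$, or we are inside $E_i$. In the latter case $|x|\geq s/C$, and hence $\ell_i\leq s-cs^2$. The Carleman estimate and interior estimates give
$$\|v\|_{W_i}\leq C_s\big(e^{\tau(s-cs^2+s^3)}\|v\|_{E_i}+e^{-\tau(s-3s^3)}\|v\|_{\Omega_i}\big).$$
For small $s$, optimizing in $\tau$ yields \eqref{three} with $\theta_i>\frac12$, and Lemma \ref{cross} gives a joint solution on $W_1\times W_2$. If $(x,y)$ is near $(0,0)$ and $\rho(x,y)>0$, moving $y$ in the direction $e_2$ increases $\rho$ and $\ell_2$ and leads into the interior of $E_2$. So the new solution agrees with the old one at $(x,y)$, by unique continuation.
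\end{proof}

We shall apply this to a distance function $\rho$, minus a constant. If the curvature is at most $-\kappa$ and $\kappa\rho^2$ is bounded, the second variation formula gives
\begin{equation}\label{hess}
\nabla^2\rho(z,z)\geq c\kappa\rho\,\big(|z_1^\perp|^2+|z_2^\perp|^2\big).
\end{equation}
The local extensions across a level set of $\rho$ fit together, by unique continuation in $y$ along the geodesics issuing from $x$.

For a trace-free symmetric $k$-tensor $U$, let $DU$ be the trace-free symmetric part of $\nabla U$. Solutions of $DU=0$ are conformal Killing tensors. With indices raised the equation is conformally invariant. On a connected open subset of $\mr^{n+1}$, $n\geq2$, its solutions are polynomials of degree at most $2k$ \cite{E}.

\begin{lemma}\label{killing}
Let $k\geq1$ and $\Omega=\{\psi>s\}$, $s\geq0$. If $\eps$ is small and $U\in C^\infty(\Omega)$ has finite $C^{2k}(\Omega)$ norm, then
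$$\|U\|_{C^{2k}(\Omega)}\leq C_k\|DU\|_{C^{2k}(\Omega)}.$$
\end{lemma}
\begin{proof}
There are no Euclidean solutions homogeneous of degree $2k+1$, so linear algebra gives the pointwise bound
$$|\nabla^{2k+1}U|\leq C\Big(|\nabla^{2k}DU|+\sum_{i\leq2k}|\nabla^iU|\Big).$$
If the lemma fails, there is a sequence with $\eps\to0$, $\|U\|_{C^{2k}}=1$ and $\|DU\|_{C^{2k}}\to0$. Centre charts at points where the norm is almost attained. On the cones with these vertices a subsequence converges locally in $C^{2k}$, up to the vertex. The limit is a bounded nonzero conformal Killing tensor on a cone in $\mh^{n+1}$.

In half-space coordinates $(z_0,z')$, with indices raised, it is a polynomial $U(z,\xi)$ which is harmonic in $\xi$, and $|\xi|^2$ divides $\xi\cdot\p_zU$. Boundedness means that it is $O(z_0^k)$ near an open part of the boundary. So its lowest term in $z_0$ is $z_0^lU_l(z',\xi)$ with $l\geq1$. Then $|\xi|^2$ divides $\xi_0U_l$, and hence $U_l$. This is impossible for a nonzero harmonic polynomial.
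\end{proof}

We now set up the induction. Let $j_0$ be large, and for $j\geq j_0$ put
$$\omega_{j_0}=2^{j_0}\psi,\qquad\omega_{j+1}=2\omega_j-4j^2,\qquad r_j=e^{-\omega_j},\qquad\Omega_j=\{\omega_j>j^2\}.$$
Then $\omega_j=2^j(\psi-s_j)$ with $0\leq s_j<\frac14$. So every $\Omega_j$ contains $\{\psi>\frac12\}$, and $r_j\to0$ there. Consider the statement

\smallskip\noindent
$(\mathrm E_j)$\quad \emph{$K$ extends as a joint solution to $\{x\in\Omega_j,\ d(x,y)>r_j(x)\}$, and $|K(x,y)|\leq r_j(x)^{-n-1}$ when $r_j(x)<d(x,y)<2r_j(x)$.}
\smallskip

The constants below do not depend on $j$ or $j_0$.

\begin{lemma}\label{moments}
Let $N\geq5n+20$. If $(\mathrm E_j)$ holds, $x\in\Omega_j$ and $r=r_j(x)$, then the coefficients of $Q$ and their first derivatives are $O(r^{N/5})$ at $x$, and
$$|K(x,y)-G(x,y)|\leq Cr^{N/5}\qquad\text{for }d(x,y)\geq\tfrac12r^{1/4}.$$
\end{lemma}
\begin{proof}
By \eqref{flux} with a cutoff at scale $r$, $|Tv(x)|\leq Cr^{-2}\|v\|_{C^1(B(x,2r))}$. Apply this to $v-v^{x,b}$, where $b=(v_0(x),\dots,v_N(x),0,0)$. This solution has zero $N$-jet at $x$. With $\cT=\sum_{k=2}^NT_k\cdot\nabla^k$, we get from \eqref{norm}
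\begin{equation}\label{taylor}
|(T-1-\cT)v(x)|\leq Cr^{N-2}\|v\|_{C^{N+1}(B(x,2r))}.
\end{equation}

Let $\Omega=\{\psi>s\}\subset\Omega_j$, let $\|\cdot\|$ be the supremum norm on $\Omega$, and put
$$\delta=\|r_j^{N-2}\|,\qquad e=\sum_{k=2}^N\|T_k\|.$$
Fix $\vartheta<1$ with $\vartheta^{2N+1}\geq\frac34$. If a tensor is bounded with derivatives on a cone of unit length, interpolation bounds any given derivative by $C$ times the $\vartheta$-th power of its supremum there. Each point of $\Omega$ is the vertex of such a cone in $\Omega$. We apply this to \eqref{taylor} with $v=v^{x,b}$, $|b|\leq1$. Since $P'Tv=0$ and $Pv=0$, it follows that
\begin{equation}\label{ident}
Qv+[P,\cT]v+Q\cT v=O(\delta^\vartheta)\qquad\text{at }x\in\Omega .
\end{equation}

The left side is a linear expression in $v_0(x),\dots,v_{N+2}(x)$. These are arbitrary, so each of its coefficients is $O(\delta^\vartheta)$. The operator $[P,T_l\cdot\nabla^l]$ has order $l+1$, its coefficients are bounded by the $C^2$ norm of $T_l$, and the coefficient of $v_{l+1}$ is $-2DT_l$. As the principal symbol of $Q$ is trace-free, the coefficients of $v_0,v_1,v_2$ in \eqref{ident} give
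$$\|Q\|\leq C(\delta^\vartheta+e^\vartheta).$$
The coefficient of $v_{k+1}$, for $2\leq k\leq N$, then gives
$$\|DT_k\|\leq C\Big(\delta^\vartheta+e^{2\vartheta}+\sum_{k<l\leq N}\|T_l\|^\vartheta\Big).$$
By Lemma \ref{killing} and interpolation, $\|T_k\|\leq C\|DT_k\|^\vartheta$. Descending from $k=N$, we obtain $e\leq C(\delta^{3/4}+e^{3/2})$. But $e=o(1)$ by \eqref{norm}, so $e\leq C\delta^{3/4}$, and therefore $e+\|Q\|_{C^1(\Omega)}\leq C\delta^{1/2}$.

Let $s$ increase to $\psi(x)$, so that $\delta\to r^{N-2}$. This proves the claim about $Q$. Finally take $v=G(\cdot,y)$ in \eqref{taylor}. Its $C^{N+1}$ norm is $O(r^{-(N+n)/4})$, and $\frac{N-2}2-\frac{N+n}4\geq\frac N5$.
\end{proof}

\begin{lemma}\label{step}
If $N$ is large in terms of $n$, and $j_0$ is large, then $(\mathrm E_j)$ implies $(\mathrm E_{j+1})$.
\end{lemma}
\begin{proof}
In this proof $o(\cdot)$ refers to $j_0\to\infty$. Write $r=r_j(x)$. Fix $x_*\in\Omega_{j+1}$ and put
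$$\omega=\omega_{j+1}+2-\tfrac1{10}\sqrt{1+d(x_*,\cdot)^2},\qquad h=e^{-\omega},\qquad\tilde g=h^{-2}g,$$
and $\cO=\{x\in\Omega_j:h(x)<10r^{1/4}\}$. From the definitions,
\begin{equation}\label{O}
r^2\leq h\quad\text{and}\quad\omega_j\geq2j^2+\tfrac1{20}d(x_*,x)\qquad\text{on }\cO .
\end{equation}
Since $\omega_j\leq2^j$, the set $\cO$ is relatively compact in $\Omega_j$. We consider pairs with $x\in\cO$ and $d(x,y)\leq100r^{1/4}$. The derivatives of $\omega$ and $\omega_j$ are $O(2^j)$, and $2^{4j}r^{1/4}=o(1)$. So $h$ and $r_j$ are almost constant on these balls, and the $\tilde g$-distance $\rho(x,y)$ is smooth off the diagonal and equals $(1+o(1))d(x,y)/h$.

The sectional curvature of $\tilde g$ on a plane is at most $h^2$ times the curvature of $g$ minus the trace of $\nabla^2\omega$ on that plane. The contribution of $\psi$ to the trace is positive, and $\nabla^2\sqrt{1+d(x_*,\cdot)^2}\leq2g$. So $\tilde g$ has curvature at most $-h^2/2$, and \eqref{hess} holds with $\kappa=h(x)^2/3$.

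Let $\tilde P=h^{\frac{n+3}2}Ph^{-\frac{n-1}2}=\Delta_{\tilde g}+\tilde q$, and define $\tilde P'$ from $P'$ in the same way. Let $\tilde g'$ be the metric given by the principal part of $\tilde P'$. By Lemma \ref{moments} the coefficients of $\tilde P'-\tilde P$ are $O(r^{N/5})$ in the $C^1$ norm of $\tilde g$, and $r^{N/5}=o(h^2)$. Measured with $\tilde g$, the curvature of $\tilde g$ and $\tilde q$ are $O(4^jh^2)$, and their gradients are $O(8^jh^3)$. The Jacobi equation gives
$$-\Delta_{\tilde g,y}\rho=\frac n\rho-\frac1{\rho^2}\int_0^\rho s^2\widetilde{\operatorname{Ric}}(\dot\gamma(s),\dot\gamma(s))\,ds+O(16^jh^4\rho^3)$$
along the geodesic $\gamma$ from $x$ to $y$. Since $h\rho=O(r^{1/4})$, it follows that
\begin{equation}\label{small}
(\Delta_{\tilde g,x}-\Delta_{\tilde g,y})\rho=o(h^2\rho),\qquad\tilde q(x)-\tilde q(y)=o(h^2),\qquad\tilde q=o(\rho^{-2}).
\end{equation}

\emph{Continuation.} We claim that $K$ extends to $\{x\in\cO,\ \rho>s\}$ for every $s\geq\frac12$. Over points where $sh\geq2r$ there is nothing to prove, so this holds for large $s$. If it holds for some $s>\frac12$, apply Lemma \ref{hartogs}, with the metrics $\tilde g',\tilde g$, on the compact set $\{sh\leq3r,\ \rho=s\}$. Its hypothesis follows from \eqref{hess}, because $\tilde g'-\tilde g=o(h^2)$ in $C^1$. So the claim holds for a smaller $s$. The set of admissible $s$ is clearly closed, and the claim follows.

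\emph{The estimate.} Let $\chi(x,y)$ be a standard cutoff function of $d(x,y)/r^{1/4}$, equal to $1$ on $[0,1]$ and supported in $[0,2]$, and put
$$w=\chi\,\big(h(x)h(y)\big)^{\frac{n-1}2}(K-G),\qquad S=|\tilde P'_xw|+|\tilde P_yw| .$$
The support of $w$ in $\{x\in\cO,\ \rho\geq1\}$ is compact, and all integrals are over this set. The contributions to $S$ come from $Q_xG$ and from the derivatives of $\chi$. Lemma \ref{moments}, with the interior gradient estimate at scale $r^{1/4}$ for $(P'_x+P_y)(K-G)=-Q_xG$, gives
\begin{equation}\label{S}
S\leq Cr^{N/5-n}.
\end{equation}

Following \cite{CFKU}, we combine the two equations so that the level sets of $\rho$ are exactly characteristic. Let $\mathbf g_\pm$ be the metrics on the product whose dual forms are
$$|d_x\rho|_{\tilde g'}^{-2}\,|\xi|^2_{\tilde g'}\pm|\eta|_{\tilde g}^2 .$$
They have the same volume form, they differ from $\tilde g\oplus\pm\tilde g$ by $o(h^2)$ in $C^1$, and $|d\rho|_+^2=2$, $|d\rho|_-^2=0$. Unmarked gradients and norms refer to $\mathbf g_+$, and $\nabla^\top$ is the gradient along the level sets of $\rho$. For a large constant $A$ put
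$$e=|\nabla w|^2+\rho^{-2}w^2,\qquad\mu=h(x)^2\rho(\rho-1)^A,\qquad I=\int\mu e .$$
By \eqref{small},
\begin{equation}\label{lap}
|\Delta_-w|\leq2S+o(h^2\rho)e^{1/2},\quad|\Delta_+w|\leq2S+o(\rho^{-1})e^{1/2},\quad\Delta_-\rho=o(h^2\rho).
\end{equation}
For either metric, and a vector field $Y$ vanishing on $\rho=1$, we have Rellich's identity
\begin{equation}\label{rellich}
\int(\Delta w)\,Yw=\int\langle\nabla_{\nabla w}Y,\nabla w\rangle-\tfrac12(\dv Y)\langle\nabla w,\nabla w\rangle .
\end{equation}

First take $\mathbf g_-$ and $Y=(\rho-1)^AZ$, where $Z=\nabla_-\rho$. Since $Z\rho=0$, the right side is
$$\int A(\rho-1)^{A-1}(Zw)^2+(\rho-1)^A\Big(\nabla_-^2\rho(\nabla_-w,\nabla_-w)+\tfrac12(\Delta_-\rho)|dw|_-^2\Big).$$
The metrics $\tilde g\oplus\pm\tilde g$ have the same connection, so \eqref{hess} applies to this Hessian, up to $o(h^2)e$. It controls the derivatives of $w$ normal to the geodesic from $x$ to $y$. The remaining direction tangent to the level set is $Z$, and $(\rho-1)^{A-1}\geq\mu$. Hence, by \eqref{lap},
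\begin{equation}\label{r1}
\int\mu|\nabla^\top w|^2\leq o(1)I+C\int(\rho-1)^ASe^{1/2}.
\end{equation}

Next take $\mathbf g_+$ and $Y=(\rho-1)\mu\nabla\rho$. We have $|\nabla^2\rho|\leq C/\rho$ and $\rho|\nabla\log h|=o(1)$. So $\nabla Y=A\mu\,d\rho\otimes\nabla\rho+O(\mu)$, with an implied constant depending only on $n$. The right side of \eqref{rellich} is
$$\int A\mu\big(|\nabla w|^2-2|\nabla^\top w|^2\big)+O(\mu|\nabla w|^2).$$
Fix $A=A(n)$ large. Since $\rho\mu\leq(\rho-1)^A$, we obtain
\begin{equation}\label{r2}
\int\mu|\nabla w|^2\leq C\int\mu|\nabla^\top w|^2+o(1)I+C\int(\rho-1)^ASe^{1/2}.
\end{equation}
For the same field $\dv(\rho^{-2}Y)\geq\rho^{-2}\mu$, and integrating against $w^2$ gives the Hardy inequality $\int\mu\rho^{-2}w^2\leq C\int\mu|\nabla w|^2$. Combining this with \eqref{r1}, \eqref{r2} and the Cauchy--Schwarz inequality,
$$I\leq C\int h^{-2}\rho^AS^2\leq C\int_\cO r^{2N/5-2A-6n-8}\,dV_g(x).$$
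In the last step we used \eqref{S} and $h^{-1},\rho\leq r^{-2}$. We now fix $N$ so that the exponent is at least $20(n+1)$. By \eqref{O} the integrand is at most $e^{-(n+1)d(x_*,x)}$, and so $I\leq C$.

At $x_*$ we have $h=e^{-1.9}r_{j+1}$ and $r_{j+1}\leq e^{-j^2/4}r^{1/4}$. So $x_*\in\cO$, and the points with $r_{j+1}<d(x_*,y)<2r_{j+1}$ have $6<\rho<14$. On the unit $\mathbf g_+$-balls about them $\chi=1$ and $\|w\|_{L^2}\leq C/h$. The function $(h(x)h(y))^{\frac{n-1}2}G$ is bounded there. Interior estimates for $\tilde P'_x+\tilde P_y$ now give $|K|\leq Ch^{-n}\leq r_{j+1}^{-n-1}$. The extensions obtained near different points $x_*$ agree by unique continuation in $y$, and $(\mathrm E_{j+1})$ follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{vanish}]
Fix $N$ and $j_0$ as in Lemma \ref{step}, and let $s_0=\frac12\exp(-2^{j_0})$. For small $\eps$, \eqref{hess} and \eqref{norm} show that Lemma \ref{hartogs} applies uniformly to $\rho=d(x,y)-s$ for $s_0\leq s\leq R+5$. A bounded number of applications extends $K$ to $d(x,y)>s_0$, with a uniform bound. Each application costs at most a unit neighbourhood of the edge of the domain of $x$, and this determines $L_0$.

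Since $K-G=o(1)$ for $d(x,y)>R+4$, three-ball inequalities in $y$ give $K-G=o(1)$ for $d(x,y)\geq2s_0$. As $G\leq Cd^{1-n}$ near the diagonal, $(\mathrm E_{j_0})$ holds for small $\eps$. So $(\mathrm E_j)$ holds for every $j\geq j_0$, and Lemma \ref{moments} gives $Q=0$ on $\{\psi>\frac12\}$.
\end{proof}

\section{Recovering the Metric and the Potential}\label{sec:rec}

We now prove Theorem \ref{main} and its corollaries.

\begin{proof}[Proof of Theorem \ref{main} (1)]
Take the vertex of $\psi$ far out on a ray to $f\xi_0$, with that ray as axis. Proposition \ref{vanish} and \eqref{Q} show that $\varphi u^{-1}P_1u=P_2$ on a connected neighbourhood of $f\xi_0$. The principal symbols give $g_2=\varphi^{-1}g_1$. The left side is symmetric for the density $\varphi^{-1}u^2dV_{g_1}$, and the right side for $\varphi^{-(n+1)/2}dV_{g_1}$. The first order terms of an elliptic operator determine such a density up to a constant. After multiplying $u$ by a constant we therefore have $\varphi=u^{-4/(n-1)}$, which is \eqref{gauge}.
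\end{proof}

\begin{lemma}\label{unique}
Let $(F,u)$ be any conformal equivalence which extends $f$ on a connected neighbourhood of a point of $\Gamma_1$. If $v$ is a decaying solution of $P_2$, then $uF^*v$ matches $v$. For each $x$ in the domain of $F$,
\begin{equation}\label{poisson}
\cG_1(x,\cdot)\ \text{ matches }\ u(x)\cG_2(Fx,\cdot)\quad\text{on all of }\Gamma_1 .
\end{equation}
In particular $F(x)$ and $u(x)$ are determined by $x$ and $f$.
\end{lemma}
\begin{proof}
The map $v\mapsto uF^*v$ preserves solutions and square integrability. So $\tr(uF^*v)=b\cdot(\tr v)\circ f$, where $b=\tr(uF^*\varpi_2)\geq0$. The kernel $u(x)u(y)\cG_2(Fx,Fy)$ is a fundamental solution of $P_1$ which is bounded on $L^2$. As in \eqref{H}, it differs from $\cG_1$ by $O(\varpi_1\otimes\varpi_1)$. Hence
$$b(\xi)b(\eta)\Theta_2(f\xi,f\eta)=\Theta_1(\xi,\eta)+O(1).$$
Letting $\eta\to\xi$ and using \eqref{data} gives $ab=1$, which is the first claim.

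For $\eta\in\Gamma_1$, the functions
$$x\mapsto a(\eta)\tr\cG_1(x,\cdot)(\eta),\qquad x\mapsto u(x)\tr\cG_2(Fx,\cdot)(f\eta)$$
are solutions of $P_1$ which decay away from $\eta$. Their traces at $\xi$ are $a(\eta)\Theta_1(\xi,\eta)$ and $a(\xi)^{-1}\Theta_2(f\xi,f\eta)$, which are equal. Corollary \ref{ucp} gives \eqref{poisson}, and also the last claim.
\end{proof}

For the compact part we use the following case of \cite[Theorem 1.1]{CFKU}. \emph{Let $Y_1,Y_2$ be smooth compact connected Riemannian manifolds with boundary, of the same dimension at least three, carrying smooth potentials, and let $\iota:\p Y_1\to\p Y_2$ be a diffeomorphism. Suppose that the Cauchy data $(v,\p_\nu v\,dS)$ of every smooth solution of the Schr\"odinger equation on $Y_1$ are the pull-back of those of a solution on $Y_2$. Then $\iota$ extends to a conformal equivalence $\Phi:Y_1\to Y_2$, smooth up to the boundary, whose factor $c$ satisfies $c=1$ and $\p_\nu c=0$ on $\p Y_1$.}

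\begin{proof}[Proof of Theorem \ref{main} (2)]
Uniqueness is contained in Lemma \ref{unique}. By the same lemma the local extensions agree on overlaps. They define a local homeomorphism near $\p M_1$ which is injective on $\p M_1$, hence a homeomorphism $F:U_1\to U_2$ between neighbourhoods of the boundaries. We may assume that every component of $U_1$ meets $\p M_1$. Lemma \ref{unique} and Corollary \ref{ucp} give
$$\cG_1(x,y)=u(x)u(y)\cG_2(Fx,Fy),\qquad x,y\in U_1 .$$
Shrink $U_1$, extend $u$ to a smooth positive function on $M_1$, and change $(g_1,V_1)$ by this conformal factor. Then $F$ identifies the metrics, the operators and the Green functions on $U_1$ and $U_2$.

Choose large, smooth, compact, connected domains $Y_j\subset M_j$, with $M_j\setminus U_j$ in their interiors, whose complements correspond under $F$. Let $v$ be a smooth solution on $Y_1$, and extend it to $C_c^\infty(M_1)$. Then $v=\cG_1P_1v$, and $P_1v$ is supported in $U_1$. The function $\cG_2F_*P_1v$ is a solution on $Y_2$ and agrees with $F_*v$ on $U_2$. So the quoted theorem applies with $\iota=F|_{\p Y_1}$.

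For $y\notin Y_2$, the solutions $c\,\Phi^*\cG_2(\cdot,y)$ and $F^*\cG_2(\cdot,y)$ have the same Cauchy data on $\p Y_1$, so they agree on a collar of $\p Y_1$ in $Y_1$. Letting $y$ vary, we get $\Phi=F$ and $c=1$ on that collar, by Corollary \ref{ucp}. Thus $\Phi$ and $F$ fit together to give the required map.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:iso} and \ref{cor:pot}]
If $V_1=V_2=0$, then \eqref{gauge} with $v=1$ reads
\begin{equation}\label{yam}
\Delta_{g_1}u=\zeta(n-\zeta)\big(u-u^{\frac{n+3}{n-1}}\big).
\end{equation}
The manifold $M_1$ is complete with bounded curvature, and $\log u$ is bounded. When $\zeta(n-\zeta)>0$, the Omori--Yau maximum principle gives $\sup u\leq1\leq\inf u$, so $F$ is an isometry. For the second corollary, a conformal diffeomorphism of $\mh^{n+1}$ is an isometry by Liouville's theorem, and is the identity if it fixes the boundary. So $u=1$ and $P_1=P_2$.
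\end{proof}

\section{Harmonic Measure For Closed Manifolds}\label{sec:closed}

In this section $\zeta=n$ and $V=0$, so that $P$ is the Laplacian. Let $Z$ be a closed negatively curved manifold with universal cover $X$. Let $\nu$ be the harmonic measure seen from $o\in X$, and define $\Theta$ using the weight with pole $o$. It is known that $\nu$ has full support and no atoms, and that the measure
\begin{equation}\label{current}
\Theta(\xi,\eta)\,d\nu(\xi)\,d\nu(\eta)
\end{equation}
on pairs of distinct boundary points is invariant and ergodic under $\pi_1(Z)$; see Ledrappier \cite{L} and Kaimanovich \cite{K}. Thus the measure class of $\nu$ contains the scattering data at zero energy.

\begin{proof}[Proof of Theorem \ref{closed}]
Identify the two groups, and identify the boundaries by $f$. If $\nu_1$ and $\nu_2$ are not mutually singular, neither are the two measures \eqref{current}. Being invariant and ergodic, they are then proportional. So the $\nu_j$ are equivalent, and the positive continuous function $q=\Theta_2/\Theta_1$ equals $c\,\lambda(\xi)\lambda(\eta)$ almost everywhere, where $\lambda=d\nu_1/d\nu_2$. By continuity and full support,
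$$a(\xi)^2=\frac{q(\xi,\eta)\,q(\xi,\eta')}{q(\eta,\eta')}$$
is independent of $\eta$ and $\eta'$, the three points being distinct. This defines a positive continuous function $a$ with $q=a\otimes a$. So $f$ preserves the scattering kernel.

By Theorem \ref{main}, $f$ extends to a unique conformal equivalence $F:X_1\to X_2$. For a deck transformation $\gamma$, the map $\gamma^{-1}F\gamma$ is another such extension, so $F$ is equivariant. Its factor $u$ descends to $Z_1$ and is harmonic by \eqref{yam}, hence constant. Therefore $F$ descends to a homothety which induces the given isomorphism.
\end{proof}

\end{document}
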